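\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Arithmeticity of lattices with an abelian cusp\\ in products of at least three trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an irreducible lattice in a product of at least three locally finite trees is arithmetic as soon as it has one cusp whose horocyclic group is virtually abelian. Nothing is assumed about linearity, local actions or the closures of the projections, and the trees turn out to be Bruhat--Tits trees. The statement is false for two trees. We deduce that such a lattice has only finitely many overlattices.

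\medskip

Nous montrons qu'un r\'eseau irr\'eductible d'un produit d'au moins trois arbres localement finis est arithm\'etique d\`es qu'il poss\`ede une pointe dont le groupe horocyclique est virtuellement ab\'elien. Un tel r\'eseau n'a qu'un nombre fini de surr\'eseaux.
\end{abstract}

\paragraph{Introduction.}
Irreducible lattices in semisimple groups of rank at least two over local fields are arithmetic (\cite{M}, \cite{V}). For lattices acting on trees, how much of this rigidity survives depends on the number of trees. With one tree there are infinite towers of lattices \cite{BK}, and the number $u_\Gamma(n)$ of overlattices containing a lattice $\Gamma$ with index $n$ becomes an object of study (\cite{BL}, \cite{L}). With two trees there are irreducible lattices which are not even linear. Cocompact ones were found by Wise \cite{W} and by Burger and Mozes \cite{BM}, and non-cocompact ones come from twin trees \cite{RR}.

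These constructions have no known counterpart with three trees. It is an open problem whether a lattice with dense projections in a product of three or more boundary-transitive groups of tree automorphisms must be arithmetic. The known results in this direction make assumptions on the lattice or on the factors. Burger, Mozes and Zimmer \cite{BMZ} start from a linear representation. Caprace and Monod \cite{CM} prove arithmeticity in products of at least three complete Kac--Moody groups of simply laced type. Radu \cite{Rad} excludes certain cocompact lattices with prescribed local actions in a product of three $6$-regular trees. Ronan \cite{Ro} found rigidity phenomena for three or more trees linked by a codistance.

In the real case, one of the first arithmeticity theorems concerned groups with a cusp of Hilbert modular type. It is due to Selberg \cite{S}; see \cite{O} and \cite{BeM} for its modern forms. In this paper we prove the corresponding theorem for arbitrary trees. The ambient algebraic group is now part of the conclusion.

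\paragraph{}
Let $T_1,\dots,T_r$ be locally finite trees with all valences at least $3$. Put $\A=\prod_i\Aut(T_i)$ and $X=\prod_i VT_i$. A subgroup $\Gamma$ of $\A$ is \textit{discrete} if the stabilizers $\Gamma_x$, $x\in X$, are finite. It is a \textit{lattice} if moreover $\Vol(\Gamma)=\sum_{x\in\Gamma\backslash X}1/|\Gamma_x|$ is finite. We call $\Gamma$ \textit{irreducible} if every projection $\pr_i:\Gamma\to\Aut(T_i)$ is injective. For lattices in adjoint algebraic groups this is the usual notion. Asking only for non-discrete projections allows quite different examples \cite{CV}.

For a tuple of ends $\xi=(\xi_1,\dots,\xi_r)$, let $b_{\xi_i}:VT_i\to\Z$ be a Busemann function increasing towards $\xi_i$. The \textit{horocyclic group} $V_\xi$ consists of the elements of $\Gamma_\xi$ which preserve every $b_{\xi_i}$. We say that $\xi$ is a \textit{cusp} of $\Gamma$ if, for some real numbers $a_i>0$, the function
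$$h_\xi(x)=\sum_i a_i\, b_{\xi_i}(x_i)$$
is $\Gamma_\xi$-invariant and $\Gamma_\xi$ has finitely many orbits on each slab $\{x\in X:|h_\xi(x)|\le R\}$. The cusp is \textit{abelian} if $V_\xi$ is virtually abelian. The model is the point $\infty$ for $PGL_2(\mathcal O_S)$, where $\mathcal O_S$ is the ring of $S$-integers of a global function field and $|S|=r$.

\begin{theo}\label{A}
Let $r\ge3$ and let $\Gamma$ be an irreducible lattice in $\A$ with an abelian cusp. Then there is a prime $p$ such that each $T_i$ is the Bruhat--Tits tree of a simple algebraic group of rank one over a local field of characteristic $p$, and $\Gamma$ is arithmetic.
\end{theo}

As usual, arithmetic means commensurable with $\psi(\mathbf G(\mathcal O_S))$, where $\mathbf G$ is an almost simple group over a global field $K$ and $\psi:\prod_{v\in S}\mathbf G(K_v)\to\A$ is a continuous homomorphism with compact kernel and closed cocompact image.

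The bound $r\ge 3$ is sharp. The twin tree lattices with commuting root groups over two finite fields of different characteristics (see \cite{RR}) are irreducible and have abelian cusps, but their trees are not Bruhat--Tits trees.

\begin{cor}\label{B}
A lattice as in Theorem \ref{A} has only finitely many overlattices in $\A$. In particular $u_\Gamma(n)=0$ for all large $n$.
\end{cor}

The main step does not need finite covolume.

\begin{theo}\label{C}
Let $r\geq 3$ and let $\Gamma$ be an irreducible discrete subgroup of $\A$ with an abelian cusp $\xi$ such that $\Gamma\ne\Gamma_\xi$. Then the closure $G_i$ of $\pr_i(\Gamma)$ is $2$-transitive on $\partial T_i$. The stabilizer of $\xi_i$ in $G_i$ has a closed abelian normal subgroup acting simply transitively on $\partial T_i-\{\xi_i\}$.
\end{theo}

In other words, $\partial T_i$ is a Moufang set with closed abelian root groups. Moufang sets at infinity of trees were studied by Caprace and De Medts \cite{CD}, and those with abelian root groups were classified by Caprace and Gr\"uninger \cite{CG}. We use this classification and a theorem of Raghunathan \cite{Rag} to pass from Theorem \ref{C} to Theorem \ref{A}. Theorem \ref{C} depends on neither.

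Our strategy is the following. Every cusp makes the rest of $\partial T_1$ an affine space. Any two cusps are fixed by a common group $\Z^{r-1}$, which plays the role of the group of units in Selberg's theorem (section 1). When $r\ge3$, this group contains a ``rotation'' of infinite order which fixes a line of $T_1$ pointwise. A parallelogram in the affine space of one cusp gives a relation between four rotations. Each rotation is also affine for the cusp at the other end of its line, and this controls the relation when the first cusp moves. The control is uniform over the powers of the rotations, so it passes to the closure of $\Gamma$ (section 2).

\section{Preliminaries}
In this section we fix notation for the boundary of a tree, derive the basic properties of cusps, and state the results that we quote.

\paragraph{1.1. The boundary of a tree}
Let $T$ be a locally finite tree with all valences at least $3$ and with a base vertex $o$. The group $\Aut(T)$ acts faithfully on $\partial T$. Put $d(\alpha,\alpha')=2^{-l}$, where $l$ is the length of the common part of the rays from $o$ to the ends $\alpha$ and $\alpha'$. This is an ultrametric, and $a\in\Aut(T)$ is $2^{\mathrm{dist}(o,ao)}$-Lipschitz for it. Let $\|g\|=\sup_\alpha d(g\alpha,\alpha)$. Then
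\begin{equation}\label{norm}
\|gg'\|\le\max(\|g\|,\|g'\|),\qquad \|g^{-1}\|=\|g\|,\qquad \|aga^{-1}\|\le2^{\mathrm{dist}(o,ao)}\|g\|.
\end{equation}

Normalize Busemann functions by $b_\zeta(o)=0$. If the lines from $\alpha$ and $\alpha'$ to an end $\zeta$ merge at the vertex $x$, put $d_\zeta(\alpha,\alpha')=2^{b_\zeta(x)}$. This is an ultrametric on $\partial T-\{\zeta\}$ with compact balls, and
\begin{equation}\label{horo}
d(\alpha,\alpha')=d_\zeta(\alpha,\alpha')\,d(\alpha,\zeta)\,d(\alpha',\zeta).
\end{equation}
Every $g\in\Aut(T)$ is a similarity from $d_\zeta$ to $d_{g\zeta}$. If $g$ fixes $\zeta$ and adds $k$ to $b_\zeta$, its ratio is $2^k$.

A \textit{translation group at $\zeta$} is a closed abelian subgroup $U$ of $\Aut(T)$ which fixes $\zeta$, preserves $b_\zeta$ and is simply transitive on $\partial T-\{\zeta\}$. We regard $\partial T-\{\zeta\}$ as an affine space over $U$ and write $\alpha-\alpha'$ for the element of $U$ taking $\alpha'$ to $\alpha$. The number $|u|=d_\zeta(u\alpha,\alpha)$ does not depend on $\alpha$, and $u$ fixes exactly the vertices $x$ with $2^{b_\zeta(x)}\ge|u|$. By (\ref{horo}),
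\begin{equation}\label{trans}
\|u\|\le|u|\ \text{ for all } u\in U,\qquad |u|\le C_R\|u\|\ \text{ if } |u|\le R,
\end{equation}
where $C_R$ depends only on $R$ and $\zeta$.

\paragraph{1.2. Cusps}
Let $r\ge2$, let $\Gamma\subset\A$ be discrete, and let $\Cu$ be the $\Gamma$-orbit of an abelian cusp. We use the same weights $a=(a_i)$ for all $\xi\in\Cu$. Put $b_\xi=(b_{\xi_i})_i:X\to\Z^r$, and define the homomorphism $\beta_\xi:\Gamma_\xi\to\Z^r$ by $b_\xi(gx)=b_\xi(x)+\beta_\xi(g)$. Its kernel is $V_\xi$. Finitely many elements of $V_\xi$ fix a common vertex of $X$, so $V_\xi$ is locally finite.

The image $\Lambda$ of $\beta_\xi$ does not depend on $\xi\in\Cu$. It lies in the hyperplane $a^\perp$ and has finitely many orbits on each set $\{m\in\Z^r:|a\cdot m|\le R\}$. Hence it is a lattice in $a^\perp$, of rank $r-1$.

Two points of a fiber of $b_\xi$ which are in the same $\Gamma_\xi$-orbit are in the same $V_\xi$-orbit. Therefore, for every $R$,
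\begin{equation}\label{fibers}
\text{the number of $V_\xi$-orbits on $b_\xi^{-1}(m)$ is bounded for $|a\cdot m|\le R$.}
\end{equation}

Let $F$ be the subgroup of elements of $V_\xi$ with finite conjugacy class in $V_\xi$, and let $W_\xi$ be the center of $F$. If $V_0$ is an abelian subgroup of finite index in $V_\xi$, then $F$ is a finite union of cosets $f_jV_0$. The centralizer of all the $f_j$ in $V_0$ has finite index and lies in $W_\xi$. Thus $W_\xi$ is an abelian characteristic subgroup of finite index in $V_\xi$, and $W_{\gamma\xi}=\gamma W_\xi\gamma^{-1}$ for $\gamma\in\Gamma$.

\begin{lem}\label{L1}
For $\xi\in\Cu$, the closure $U^i_\xi$ of $\pr_i(W_\xi)$ is a translation group at $\xi_i$.
\end{lem}

\noindent\textit{Proof.}
Since $r\geq 2$, every level set of $b_{\xi_i}$ is the projection of a fiber $b_\xi^{-1}(m)$ with $|a\cdot m|\le\max_j a_j$. By (\ref{fibers}), the number of $W_\xi$-orbits on these level sets is bounded.

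For $\alpha\ne\xi_i$, let $\alpha(k)$ be the vertex of level $k$ on the line from $\alpha$ to $\xi_i$. Write $\alpha\sim_k\alpha'$ if $\alpha(k)$ and $\alpha'(k)$ are in the same $W_\xi$-orbit. These equivalence relations have boundedly many classes, all closed, and they get finer as $k\to-\infty$. So they stabilize. By compactness of vertex stabilizers, the limit classes are the orbits of $U^i_\xi$.

Take $t\in\Gamma_\xi$ such that the $i$-th coordinate of $\beta_\xi(t)$ is nonzero. It translates a line $(\alpha_0,\xi_i)$ of $T_i$, and some power of it preserves each of the finitely many orbits of $U^i_\xi$. Each orbit, being closed in $\partial T_i-\{\xi_i\}$, then contains $\alpha_0$. So there is only one orbit. A faithful transitive action of an abelian group is simply transitive.\qed

\begin{lem}\label{L2}
The order of $V_\xi\cap\Gamma_x$ tends to $\infty$ with $h_\xi(x)$. If $\xi,\eta\in\Cu$ are distinct, then $\xi_i\ne\eta_i$ for every $i$.
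\end{lem}

\noindent\textit{Proof.}
Let $k=\lfloor h_\xi(x)/a_1\rfloor\ge0$. Let $Y$ be the set of points obtained from $x$ by moving $x_1$ by $k$ steps away from $\xi_1$. It has at least $2^k$ elements and lies in one fiber $b_\xi^{-1}(m)$ with $|a\cdot m|\le a_1$. An element of $V_\xi$ which takes a point of $Y$ into $Y$ fixes $x$. The first assertion now follows from (\ref{fibers}).

The orders $|\Gamma_x|$ are bounded on the slab $\{|h_\eta|\le\max_ja_j\}$. So for large $R$ the horoball $\{h_\xi\ge R\}$ misses this slab. Any two points of the horoball are joined inside it by moving one coordinate by one step at a time. Hence $h_\eta$ has constant sign on it.

Moving $x_i$ towards $\xi_i$ keeps $x$ in the horoball. It sends $h_\eta$ to $+\infty$ if $\xi_i=\eta_i$, and to $-\infty$ otherwise. The second case occurs for some $i$, hence for all $i$.\qed

\begin{lem}\label{L3}
Let $\xi,\eta\in\Cu$ be distinct and let $m\in\Lambda$. There are $g\in\Gamma_\xi\cap\Gamma_\eta$ and $k\ge1$ with $\beta_\xi(g)=km=-\beta_\eta(g)$.
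\end{lem}

\noindent\textit{Proof.}
By Lemma \ref{L2} we can form the product of the lines $(\xi_i,\eta_i)$. The function $b_\xi+b_\eta$ is constant on it. For $j\ge0$, let $y_j$ be its vertex with $b_\xi(y_j)=jm$. Both $h_\xi(y_j)$ and $h_\eta(y_j)$ are independent of $j$. So there is a vertex $y$ such that, for infinitely many $j$, we have $y_j=g_jy=g_j'y$ with $g_j\in\Gamma_\xi$ and $g'_j\in\Gamma_\eta$.

As $\Gamma_y$ is finite, ${g'_j}^{-1}g_j={g'_l}^{-1}g_l$ for some $j<l$. Then $g=g_lg_j^{-1}=g'_l{g'_j}^{-1}$ fixes $\xi$ and $\eta$ and takes $y_j$ to $y_l$.\qed

\paragraph{}
From now on, $N$ runs through the factorials $1!,2!,3!,\dots$ The words \textit{for large $N$} refer to a bound which may depend on the cusps and group elements involved. Fix a nonzero $m\in\Lambda$. For each ordered pair of distinct $\xi,\eta\in\Cu$, choose $g$ and $k$ as in Lemma \ref{L3}, and for large $N$ put
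$$\rho_N(\xi,\eta)=g^{N/k}.$$

\begin{prop}\label{P1}
Let $\gamma\in\Gamma$ and let $\xi,\eta,\eta'\in\Cu$ with $\eta,\eta'\ne\xi$. For large $N$,
\begin{enumerate}
\item[(a)] $\gamma\rho_N(\xi,\eta)\gamma^{-1}=\rho_N(\gamma\xi,\gamma\eta)$,
\item[(b)] $\rho_N(\eta,\xi)=\rho_N(\xi,\eta)^{-1}$,
\item[(c)] $\rho_N(\xi,\eta')\in W_\xi\,\rho_N(\xi,\eta)$.
\end{enumerate}
\end{prop}

\noindent\textit{Proof.}
Suppose that $g,g'\in\Gamma_\xi$ and $\beta_\xi(g)=\beta_\xi(g')\ne0$. The group $W_\xi\langle g\rangle$ has finite index in $V_\xi\langle g\rangle$, so it contains ${g'}^l$ for some $l\ge1$. Comparing values of $\beta_\xi$, we get ${g'}^l\in W_\xi g^l$, and the same holds for all multiples of $l$. This gives (c).

If $g$ and $g'$ also fix $\eta$, then ${g'}^l=g^l$, because $W_\xi\cap\Gamma_\eta=1$ by Lemmas \ref{L1} and \ref{L2}. So $\rho_N(\xi,\eta)$ is independent of the choice of $g$ for large $N$. This gives (a) and (b).\qed

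\paragraph{1.3. Quoted results}
The proof of Theorem \ref{C} uses only the first of the following results.

\begin{theo}[\cite{BW}, Theorem 3.32, compact case]\label{QBW}
Let $\theta$ be an automorphism of a metrizable profinite group $M$. If $1$ is the only $g\in M$ with $\theta^j(g)\to1$ as $j\to+\infty$, then the same holds for $\theta^{-1}$.
\end{theo}

For an adjoint absolutely simple isotropic group $\mathbf H$ over a non-archimedean local field $k$, let $\mathbf H(k)^+$ be the image in $\mathbf H(k)$ of the $k$-points of its simply connected cover.

\begin{theo}[\cite{CG}, Theorem 1.1]\label{QCG}
Let $T$ be as in section 1.1. For each $\zeta\in\partial T$, let $U_\zeta$ be a closed abelian subgroup of $\Aut(T)$ which fixes $\zeta$ and is simply transitive on the other ends. Suppose that each $U_\zeta$ preserves this family under conjugation. Then $T$ is the Bruhat--Tits tree of such a group $\mathbf H$ of $k$-rank one, and the $U_\zeta$ generate $\mathbf H(k)^+$.
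\end{theo}

\begin{theo}[\cite{BT}, section 8]\label{QBT}
Every automorphism of $\mathbf H(k)^+$ is induced by a unique pair consisting of a field automorphism $\sigma$ of $k$ and a $k$-isomorphism ${}^\sigma\mathbf H\to\mathbf H$.
\end{theo}

\begin{theo}[\cite{Rag}, using \cite{V}]\label{QR}
Consider a semisimple group over a local field $k$ of positive characteristic which has at least two $k$-simple factors, all of $k$-rank one. Every non-cocompact irreducible lattice in its group of $k$-points is finitely generated and arithmetic.
\end{theo}

\section{Main results}

\paragraph{2.1.}
In this section we prove Theorem \ref{C}. We may take $i=1$. Write $T=T_1$ and $G=G_1$, and identify $\Gamma$ with $\pr_1(\Gamma)$. By Lemma \ref{L2} we may also identify $\Cu=\Gamma\xi$ with a subset of $\partial T$. Write $U_\zeta=U^1_\zeta$ for $\zeta\in\Cu$, and $U=U_\xi$.

Fix a second cusp $\eta\in\Cu$. By Lemma \ref{L1} the orbit $W_\xi\eta$ is dense in $\partial T$. The group $G$ contains $U_\xi$ and $U_\eta$, so it is $2$-transitive on $\partial T$. It remains to prove the following.

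\begin{theo}\label{T}
The group $U$ is normal in $G_\xi$.
\end{theo}

By Lemma \ref{L3} we can fix $t\in\Gamma_\xi\cap\Gamma_\eta$ which multiplies $d_\xi$ by a constant $\tau>1$. An open subgroup of $U$ normalized by $t$ is equal to $U$.

Since $\Lambda$ has rank $r-1\ge2$, it contains a nonzero $m$ whose first coordinate vanishes. This is the only place where we use $r\ge3$. Let $\rho_N$ be defined by this $m$. Then $\rho_N(\zeta,\zeta')$ fixes the line $(\zeta,\zeta')$ of $T$ pointwise.

Let $L_N$ be the automorphism of $U$ given by conjugation by $\rho_N(\xi,\eta)$. It is an isometry. Write $U$ additively and put
$$D_N=L_N-1,\qquad \delta_N=\sup_{u\ne0}\frac{|D_Nu|}{|u|}\le1.$$
We have $\delta_N>0$. Otherwise the nontrivial element $\rho_N(\xi,\eta)$ of $\Gamma$ would fix every end of $T$, contrary to irreducibility.

By Proposition \ref{P1}(c), for a cusp $\alpha\in\Cu-\{\xi\}$ and large $N$, the element $\rho_N(\xi,\alpha)$ is the affine map $x\mapsto\alpha+L_N(x-\alpha)$. Hence
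\begin{equation}\label{two}
\rho_N(\xi,\alpha)\,\rho_N(\xi,\alpha')^{-1}\ \text{ is the translation by }-D_N(\alpha-\alpha').
\end{equation}
Conjugating by $\Gamma$ and using (\ref{trans}), we get, for all $\zeta\in\Cu$, all $\alpha,\alpha'\in\Cu-\{\zeta\}$ and large $N$,
\begin{equation}\label{small}
\|\rho_N(\zeta,\alpha)\,\rho_N(\zeta,\alpha')^{-1}\|\le\delta_N\,d_\zeta(\alpha,\alpha').
\end{equation}

Now define
$$q(u)=\limsup_N\frac{|D_Nu|}{\delta_N},\qquad U^0=\{u\in U:q(u)=0\}.$$
The function $q$ is an ultrametric seminorm with $q(u)\le|u|$. So $q$ is continuous and $U^0$ is a closed subgroup.

\begin{lem}\label{L4}
We have $U^0\ne U$.
\end{lem}

\noindent\textit{Proof.}
By Proposition \ref{P1}(a), conjugation by $t$ commutes with $D_N$ for large $N$. So the supremum defining $\delta_N$ may be taken over the compact set $\{1\le|u|\le\tau\}$. On this set the functions $u\mapsto|D_Nu|/\delta_N$ are $1$-Lipschitz and have maximum at least $1$. They cannot tend to $0$ pointwise.\qed

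\paragraph{}
The next proposition is the heart of the paper. Note that an element of $G_\xi$ is a limit of elements of $\Gamma$ which need not fix $\xi$.

\begin{prop}\label{key}
Let $g\in G_\xi$ and $\alpha_1,\dots,\alpha_4\in\partial T-\{\xi\}$. If $\alpha_1-\alpha_2+\alpha_3-\alpha_4\in U^0$, then $g\alpha_1-g\alpha_2+g\alpha_3-g\alpha_4\in U^0$.
\end{prop}

\noindent\textit{Proof.}
Choose $\gamma_j\in\Gamma$ tending to $g$, and $\alpha_{l,j}\in\Cu$ tending to $\alpha_l$ for $l=1,\dots,4$. Put $\xi^j=\gamma_j\xi$ and $\eta_{l,j}=\gamma_j\alpha_{l,j}$. Then $\xi^j\to\xi$ and $\eta_{l,j}\to g\alpha_l\neq\xi$. After discarding finitely many $j$, the distances $d(\alpha_{l,j},\xi)$, $d(\eta_{l,j},\xi)$ and $d(\eta_{l,j},\xi^j)$ are bounded away from $0$. Put
$$x_j=\alpha_{1,j}-\alpha_{2,j}+\alpha_{3,j}-\alpha_{4,j},\qquad y_j=\eta_{1,j}-\eta_{2,j}+\eta_{3,j}-\eta_{4,j}.$$

Fix $j$ and let $N$ be large. The letter $C$ denotes constants independent of both $j$ and $N$. Put
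$$s_l=\rho_N(\xi,\eta_{l,j}),\qquad s'_l=\rho_N(\xi^j,\eta_{l,j}),$$
$$P=s_1s_2^{-1}s_3s_4^{-1},\qquad P'=s'_1{s'_2}^{-1}s'_3{s'_4}^{-1}.$$

By (\ref{two}), $P$ is the translation by $-D_Ny_j$. The numbers $|D_Ny_j|\le|y_j|$ are bounded, so (\ref{trans}) gives
$$|D_Ny_j|\le C\|P\|.$$
By Proposition \ref{P1}(a) and (\ref{two}), $\gamma_j^{-1}P'\gamma_j$ is the translation by $-D_Nx_j$. The $\gamma_j$ lie in a compact set, so (\ref{norm}) and (\ref{trans}) give
$$\|P'\|\le C|D_Nx_j|.$$

To compare $s_l$ with $s'_l$, we view them from their common fixed cusp $\eta_{l,j}$. By Proposition \ref{P1}(b),
$$e_l:=s_l^{-1}s'_l=\rho_N(\eta_{l,j},\xi)\,\rho_N(\eta_{l,j},\xi^j)^{-1}.$$
Thus (\ref{small}) and (\ref{horo}) give $\|e_l\|\le C\delta_N\,d(\xi,\xi^j)$. With $s=s_1s_2^{-1}s_3$, we have
$$P'=\big(s_1\,e_1e_2^{-1}\,s_1^{-1}\big)\big(s\,e_3e_4^{-1}\,s^{-1}\big)\,P.$$
The lines $(\xi,\eta_{l,j})$, for all $l$ and $j$, have a common vertex, and $s_1$ and $s$ fix it. So (\ref{norm}) gives
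$$\|P\|\le\max\big(\|P'\|,\ C\delta_N\,d(\xi,\xi^j)\big).$$

Combine the three estimates, divide by $\delta_N$, and let $N\to\infty$ with $j$ fixed. We obtain
$$q(y_j)\le C\max\big(q(x_j),\ d(\xi,\xi^j)\big).$$
Now let $j\to\infty$. Since $q$ is continuous, the proposition follows.\qed

\paragraph{}
Thus $G_\xi$ permutes the $U^0$-orbits in $\partial T-\{\xi\}$ (take $\alpha_3=\alpha_4$), and it acts by affine maps on the set of these orbits. If $U^0=0$, this is already Theorem \ref{T}. But $D_N$ might be much smaller in some directions than in others, so we have to allow $U^0\ne0$.

For $\alpha\ne\xi$ put $c(\xi,\alpha)=\{\xi\}\cup(\alpha+U^0)$, and for $g\in G$ put $c(g\xi,g\alpha)=g\,c(\xi,\alpha)$. By Proposition \ref{key} and $2$-transitivity, this defines a closed set $c(\zeta,\zeta')$ for every ordered pair of distinct ends. We call these sets \textit{circles}.

\begin{lem}\label{L5}
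\begin{enumerate}
\item[(a)] Two distinct ends lie on exactly one circle.
\item[(b)] Let $c$ and $c'$ be distinct circles through $\zeta$. There is $\kappa>0$ such that
$$d(y,c)=\kappa\,d(y,\zeta)^2\quad\text{ for all } y\in c'\text{ with }\kappa\,d(y,\zeta)<1.$$
Moreover $\kappa\le d(z,\zeta)^{-1}d(z',\zeta)^{-1}$ for all $z\in c-\{\zeta\}$ and $z'\in c'-\{\zeta\}$.
\end{enumerate}
\end{lem}

\noindent\textit{Proof.}
(a) Let $\zeta,\zeta'\in\Cu$ be distinct. An end $x$ lies on $c(\zeta,\zeta')$ if and only if
$$d(\rho_N(\zeta,\zeta')x,x)=o(\delta_N).$$
For $\zeta=\xi$ this follows from (\ref{horo}) and the definition of $U^0$. The general case follows from Proposition \ref{P1}(a).

The elements $\rho_N(\zeta,\zeta')$ fix a common vertex, so they are uniformly bi-Lipschitz. Hence the condition does not change when they are replaced by their inverses. Proposition \ref{P1}(b) now gives $c(\xi,\eta)=c(\eta,\xi)$. By $2$-transitivity, $c(\zeta,\zeta')=c(\zeta',\zeta)$ for all distinct ends. Also $c(\zeta,\zeta')=c(\zeta,x)$ for every $x\in c(\zeta,\zeta')-\{\zeta\}$, by definition. These two rules imply (a).

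(b) Write $\zeta=g\xi$ with $g\in G$. By (a), the sets $c-\{\zeta\}$ and $c'-\{\zeta\}$ are distinct closed orbits of $gU^0g^{-1}$, which acts by isometries of $d_\zeta$. So the $d_\zeta$-distance from $y\in c'-\{\zeta\}$ to $c-\{\zeta\}$ is a constant $\kappa>0$. The upper bound for $\kappa$ follows from (\ref{horo}).

Suppose that $0<\kappa\,d(y,\zeta)<1$, and take $z\in c$ with $d_\zeta(y,z)=\kappa$. By (\ref{horo}), $d(y,z)<d(z,\zeta)$. Hence $d(z,\zeta)=d(y,\zeta)$ and $d(y,z)=\kappa\,d(y,\zeta)^2$. Any $z'\in c$ with $d(y,z')\le d(y,z)$ also satisfies $d(z',\zeta)=d(y,\zeta)$, and then (\ref{horo}) gives $d(y,z')\ge\kappa\,d(y,\zeta)^2$.\qed

\paragraph{}
Let $M$ be the group of elements of $G_\xi\cap G_\eta$ which preserve every circle through $\xi$. It is closed and normalized by $t$. By Lemma \ref{L4} there are two $U^0$-orbits at positive $d_\xi$-distance, so $M$ preserves $d_\xi$. It therefore fixes the line $(\xi,\eta)$ pointwise, and it is compact.

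\begin{lem}\label{L6}
If $g\in M$ and $t^jgt^{-j}\to1$ as $j\to+\infty$, then $g=1$.
\end{lem}

\noindent\textit{Proof.}
If $U^0=0$ then $M=1$, so assume $U^0\ne0$. The circle $c(\xi,\eta)$ is $t$-invariant, so $\eta$ is not isolated in it. By $2$-transitivity, no circle has an isolated point. Also $U^0$ is a proper subgroup normalized by $t$, so it is not open. Hence the complement of $c(\xi,\eta)$ is dense.

The maps $t^jgt^{-j}$ tend to the identity uniformly on the compact set $\{\alpha:1\le d_\xi(\alpha,\eta)\le\tau\}$. It follows that
\begin{equation}\label{tangent}
d(g\alpha,\alpha)=o\big(d(\alpha,\eta)\big)\quad\text{ as }\alpha\to\eta.
\end{equation}

Let $c$ be a circle through $\eta$ which does not contain $\xi$, and let $\alpha$ tend to $\eta$ in $c-\{\eta\}$. The point $g\alpha$ lies on $c(\xi,\alpha)$. Apply Lemma \ref{L5}(b) to the circles $c$ and $c(\xi,\alpha)$ through $\alpha$. The constant $\kappa$ stays bounded, as one sees by taking $z'=\xi$ and a fixed $z\in c-\{\eta\}$. So (\ref{tangent}) gives
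$$d(g\alpha,c)=O\big(d(g\alpha,\alpha)^2\big)=o\big(d(\alpha,\eta)^2\big).$$

Suppose that $gc\ne c$. Applying Lemma \ref{L5}(b) to the circles $c$ and $gc$ through $\eta$, we find a constant $\kappa'>0$ with
$$d(g\alpha,c)=\kappa'\,d(g\alpha,\eta)^2=\kappa'\,d(\alpha,\eta)^2$$
for $\alpha$ near $\eta$. This is a contradiction, so $gc=c$.

Finally let $\alpha\notin c(\xi,\eta)$. Then $g$ preserves the circles $c(\xi,\alpha)$ and $c(\eta,\alpha)$, which meet only in $\alpha$. So $g$ fixes a dense set of ends, and $g=1$.\qed

\paragraph{}
\noindent\textit{Proof of Theorem \ref{T}.}
Let $E$ be the group of $g\in G_\xi$ which act by a translation on the affine space of $U^0$-orbits and satisfy $t^{-j}gt^j\to1$ as $j\to+\infty$. The first condition defines a normal subgroup of $G_\xi$ by Proposition \ref{key}. So does the second, because the sequence $(t^{-j}g't^j)_{j\ge0}$ is relatively compact for every $g'\in G_\xi$. Thus $E$ is normal in $G_\xi$.

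Clearly $U\subset E$, so $E=U\cdot(E\cap G_\eta)$. Moreover $E\cap G_\eta\subset M$. By Lemma \ref{L6} and Theorem \ref{QBW}, the only $g\in M$ with $t^{-j}gt^j\to1$ is $g=1$. Hence $E=U$. This proves Theorem \ref{T}, and with it Theorem \ref{C}.\qed

\paragraph{2.2.}
From now on, $\Gamma$ is a lattice as in Theorem \ref{A}, with abelian cusp $\xi$. We have $\Gamma\ne\Gamma_\xi$. Indeed, moving $x_1$ away from $\xi_1$ produces infinitely many $\Gamma_\xi$-inequivalent vertices with decreasing stabilizers in $\Gamma_\xi$, so $\Gamma_\xi$ has infinite covolume.

By Theorem \ref{T}, the $G_i$-conjugates of $U^i_\xi$ form a family as in Theorem \ref{QCG}. So $T_i$ is the Bruhat--Tits tree of an adjoint group $\mathbf H_i$ of rank one over a local field $k_i$. The group $H_i=\mathbf H_i(k_i)$ is a closed subgroup of $\Aut(T_i)$. The family generates $H_i^+$, which is therefore normal in $G_i$.

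Let $\mathbf U_\zeta$ be the unipotent radical of the parabolic subgroup of $\mathbf H_i$ fixing an end $\zeta$. A hyperbolic element of $H_i^+$ with repelling end $\xi_i$ contracts $U^i_\xi$, so $U^i_\xi\subset\mathbf U_{\xi_i}(k_i)$. Both groups are simply transitive on the other ends, so they are equal. The nontrivial torsion group $W_\xi$ embeds in each of these unipotent groups. Hence all the $k_i$ have the same characteristic $p>0$.

The centralizer of $H_i^+$ in $\Aut(T_i)$ fixes every end, so it is trivial. Theorem \ref{QBT} thus gives a homomorphism $\sigma_i$ from the normalizer of $H^+_i$ in $\Aut(T_i)$ to $\Aut(k_i)$, whose kernel contains $H_i$ with finite index. We have to show that only finitely many field automorphisms come from $\Gamma$.

For $g\in H_i^+$ fixing an end $\zeta$, let $\lambda_\zeta(g)\in k_i^\times$ be the determinant of $g$ on the Lie algebra of $\mathbf U_\zeta$. This character is trivial on $\mathbf U_\zeta(k_i)$, and $|\lambda_\zeta(g)|\ne1$ when $g$ is hyperbolic. If $g$ fixes a second end $\zeta'$, then $\lambda_{\zeta'}(g)=\lambda_\zeta(g)^{-1}$. For $\gamma$ normalizing $H_i^+$ we have
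$$\lambda_{\gamma\zeta}(\gamma g\gamma^{-1})=\sigma_i(\gamma)\big(\lambda_\zeta(g)\big).$$
In the next lemma we fix $i$, and regard $\Gamma$ as a subgroup of $\Aut(T_i)$ and $\Cu$ as a subset of $\partial T_i$.

\begin{lem}\label{L7}
Let $\eta\in\Cu-\{\xi\}$.
\begin{enumerate}
\item[(a)] Some hyperbolic $g\in\Gamma_\xi\cap\Gamma_\eta$ lies in $H_i^+$.
\item[(b)] For any such $g$, the group $\sigma_i(\Gamma)$ fixes $\lambda_\xi(g)^w$, where $w$ is the number of roots of unity in $k_i$. So it lies in a finite group depending only on $k_i$ and $\lambda_\xi(g)$.
\end{enumerate}
\end{lem}

\noindent\textit{Proof.}
(a) Define $\rho_N$ by an $m\in\Lambda$ with nonzero $i$-th coordinate, and take a third cusp $\zeta\in\Cu$. The groups $W_\xi$, $W_\eta$ and $W_\zeta$ lie in $H_i^+$. By Proposition \ref{P1}(b) and (c), for large $N$ we have modulo $H_i^+$
$$\rho_N(\xi,\eta)\equiv\rho_N(\xi,\zeta)=\rho_N(\zeta,\xi)^{-1}\equiv\rho_N(\zeta,\eta)^{-1}=\rho_N(\eta,\zeta)\equiv\rho_N(\xi,\eta)^{-1}.$$
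So we can take $g=\rho_N(\xi,\eta)^2$.

(b) Put $\lambda=\lambda_\xi(g)$. Now define $\rho_N$ by $m=\beta_\xi(g)$, so that $\rho_N(\xi,\eta)=g^N$ for large $N$. By Proposition \ref{P1}(c), for $\zeta\in\Cu-\{\xi\}$ and large $N$ we have $\rho_N(\xi,\zeta)\in H_i^+$ and $\lambda_\xi(\rho_N(\xi,\zeta))=\lambda^N$.

Let $\gamma\in\Gamma-\Gamma_\xi$. Conjugating $\rho_N(\xi,\gamma^{-1}\xi)$ by $\gamma$, we get for large $N$
$$\sigma_i(\gamma)(\lambda^N)=\lambda_{\gamma\xi}\big(\rho_N(\gamma\xi,\xi)\big)=\lambda_\xi\big(\rho_N(\xi,\gamma\xi)\big)=\lambda^N.$$
So $\sigma_i(\gamma)(\lambda)/\lambda$ is a root of unity, and $\sigma_i(\gamma)$ fixes $\lambda^w$. These elements $\gamma$ generate $\Gamma$. Finally, automorphisms of $k_i$ are continuous. Since $|\lambda|\ne1$, the field $k_i$ is a finite extension of the closed subfield generated by $\lambda^w$.\qed

\paragraph{}
\noindent\textit{Proof of Theorem \ref{A}.}
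By Lemma \ref{L7}, the group $\Gamma_0=\Gamma\cap\prod_iH_i$ has finite index in $\Gamma$. It is a lattice in $\A$, hence in the closed subgroup $\prod_iH_i$. It is irreducible, and it is not cocompact because its vertex stabilizers have unbounded orders (Lemma \ref{L2}).

Each $k_i$ is a finite separable extension of $\mathbb F_p((z))$. So by restriction of scalars we may apply Theorem \ref{QR}. It shows that $\Gamma_0$, and hence $\Gamma$, is finitely generated and arithmetic.\qed

\paragraph{2.3.}
It remains to count overlattices. Note first that every subgroup $\Gamma_1$ of finite index in $\Gamma$ has trivial centralizer in $\A$. Indeed, for $\zeta\in\Cu$, a nontrivial element of $\Gamma_1\cap W_\zeta$ fixes no end of $T_i$ except $\zeta_i$. So the centralizer fixes all the ends $\zeta_i$, and these are dense in $\partial T_i$.

\paragraph{}
\noindent\textit{Proof of Corollary \ref{B}.}
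Let $\Gamma'$ be an overlattice of $\Gamma$. The kernel of $\pr_i$ on $\Gamma'$ is finite and normal, so it is centralized by a subgroup of finite index in $\Gamma$, and it is trivial. Thus $\Gamma'$ is irreducible. It has $\xi$ as an abelian cusp, with the same function $h_\xi$.

Let $W'_\xi$ be the analogue of $W_\xi$ for $\Gamma'$. The closure of $\pr_1(W_\xi\cap W'_\xi)$ has finite index in the closures of $\pr_1(W_\xi)$ and $\pr_1(W'_\xi)$, and it is normalized by $t$. So it is equal to both. Hence $\Gamma$ and $\Gamma'$ give the same translation groups and the same group $H_1^+$. Apply Lemma \ref{L7}(b) to $\Gamma'$ with a fixed $g\in\Gamma$. It shows that the index of $\pr_1(\Gamma')\cap H_1$ in $\pr_1(\Gamma')$ is bounded independently of $\Gamma'$.

\medskip
\noindent\textbf{Claim.} There is a horoball $B=\{h_\xi\ge R\}$, independent of $\Gamma'$, such that $\gamma B\cap B=\emptyset$ for all $\gamma\in\Gamma'-\Gamma'_\xi$.

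\medskip
Choose $l$ such that the pointwise stabilizer in $H_1$ of any ball of radius $l$ in $T_1$ is a pro-$p$ group. By Lemma \ref{L2}, if $R$ is large and $x\in B$, some nontrivial element of $W_\xi$ fixes a vertex obtained from $x$ by moving $x_1$ by $l$ steps away from $\xi_1$. This element fixes $x$ and the ball of radius $l$ about $x_1$.

So if $x\in B\cap\gamma B$, there are nontrivial $u\in W_\xi$ and $v\in\gamma W_\xi\gamma^{-1}$ which fix $x$ and this ball. They generate a finite $p$-group $Q$. The stabilizer of $\xi_1$ in $Q$ contains $u$, so it fixes no other end of $T_1$, and it is its own normalizer in $Q$. As $Q$ is nilpotent, this stabilizer is all of $Q$. Thus $v$ fixes $\xi_1$, which means that $\gamma\xi_1=\xi_1$. By Lemma \ref{L2} for $\Gamma'$, we get $\gamma\xi=\xi$. This proves the claim.

\medskip
Fix $x_0\in X$. Distinct $\Gamma'$-translates of $B$ are disjoint. So for $\gamma\in\Gamma$, the orbit of $\gamma\xi$ under $\Gamma'_{x_0}$ has at most as many elements as there are vertices within distance $\mathrm{dist}(x_0,\gamma B)$ of $x_0$. This bound does not depend on $\Gamma'$.

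No nontrivial element of $H_1$ fixes $\zeta_1$ for all $\zeta\in\Cu$. Stabilizers of ends are Zariski closed, so the same holds for some finite subset of $\Cu$. The pointwise stabilizer of this subset in $\Gamma'_{x_0}$ has bounded index. It also has bounded order, since its projection meets $H_1$ trivially. Hence $|\Gamma'_{x_0}|$ is bounded independently of $\Gamma'$, and so is
$$[\Gamma':\Gamma]=\frac{\Vol(\Gamma)}{\Vol(\Gamma')}\le\Vol(\Gamma)\,|\Gamma'_{x_0}|.$$

We conclude as for one tree (see \cite{L}). An overlattice of index $n$ normalizes a subgroup of index at most $n!$ in $\Gamma$. There are finitely many such subgroups, since $\Gamma$ is finitely generated. Each is finitely generated and discrete with trivial centralizer. Its normalizer is therefore discrete and contains it with finite index. So there are finitely many overlattices.\qed

\medskip
\textit{Remark.} The general problem for three trees remains open. Our argument says nothing about cocompact lattices, and we assume the existence of a cusp instead of deducing it from non-cocompactness. We also leave aside cusps whose horocyclic group is not virtually abelian, such as those of arithmetic lattices in products of groups $SU_3$. Commutativity is used in (\ref{trans}) and (\ref{two}), and again in Theorem \ref{QCG}.

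\end{document}
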